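# Numerical characterization of the local Kähler cones of a compact complex manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a pointwise form of the Demailly–Păun theorem which applies to all real $(1,1)$-classes, nef or not. A class on a compact Kähler manifold is Kähler at a point $x$ if and only if its restricted self-intersection number is positive on every positive dimensional irreducible analytic set through $x$. This proves the conjecture of Collins and Tosatti on non-Kähler loci in every codimension. The result holds on all manifolds in the Fujiki class $\mathcal C$, and it comes with an explicit rate of vanishing for restricted volumes. The main technical step localizes the transcendental Morse inequality in a thin neighborhood of a subvariety. As an application, moving Seshadri constants depend continuously on the $(1,1)$-class.

## 0. Introduction

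By the main theorem of [DP04], the Kähler cone $\mathcal K$ of a compact Kähler manifold is a connected component of the set $\mathcal P$ of classes $\alpha$ such that $\int_Y\alpha^{\dim Y}>0$ for all irreducible analytic sets $Y$. In other words, a *nef* class which is not Kähler has self-intersection zero on some subvariety. Our aim is to find such a subvariety for *every* class, through *every* point where that class fails to be Kähler.

Let $(X,\omega)$ be a compact hermitian manifold of dimension $n$. We say that $\alpha$ is *Kähler at $x$* if it contains a Kähler current which is smooth near $x$. These classes form an open convex cone $\mathcal K_x$, and $\mathcal K=\bigcap_x\mathcal K_x$. The points where $\alpha$ is not Kähler form its *non-Kähler locus* $E_{nK}(\alpha)$, which is an analytic set [Bou04].

When $\alpha$ is not nef, the base locus has to be removed from the intersection numbers. For an irreducible analytic set $Y$ of dimension $p\ge1$, put
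$$
v_Y(\alpha,\tau)=\sup_T\int_{Y_{\rm reg}\setminus \operatorname{Sing}T}(T+\tau\omega)^p,
\qquad
\langle\alpha^p\rangle_Y=\lim_{\tau\downarrow0}v_Y(\alpha,\tau).
$$
Here $T\ge-\tau\omega$ runs over the closed currents in $\alpha$ with analytic singularities such that $Y\not\subset\operatorname{Sing}T$, and $\sup\emptyset=0$. The limit is the numerical restricted volume of Boucksom and Collins–Tosatti [CT22]. It does not depend on $\omega$.

**0.1. Main Theorem.** *Let $X$ be a compact Kähler manifold, or more generally a manifold in the Fujiki class $\mathcal C$, and let $\alpha$ be any real $(1,1)$-class. Every irreducible component $Y$ of $E_{nK}(\alpha)$ has dimension $p\geq 1$ and satisfies $\langle\alpha^p\rangle_Y=0$. Consequently, for every $x\in X$,*
$$
\mathcal K_x=\big\{\alpha\;;\ \langle\alpha^{\dim Y}\rangle_Y>0\ \text{ for all irreducible }Y\ni x,\ \dim Y\geq1\big\}.
$$

For Kähler manifolds, this statement was conjectured in [CT22]. The cases known to us are the following.

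- For nef classes it is the theorem of Collins–Tosatti [CT15], which refines both [DP04] and Nakamaye's theorem [Nak00]. For nef classes on singular spaces, see [CT16], [Vu26].
- Classes with a Zariski decomposition are treated in [CT22].
- For real Néron–Severi classes on projective manifolds, it is the main theorem of Ein–Lazarsfeld–Mustață–Nakamaye–Popa [ELMNP09], whose proof uses holomorphic sections and separation of jets.
- For arbitrary big classes, components of codimension one were treated by Witt Nyström [WN24] and Vu [Vu23]; see also [Tos26].

We obtain the Main Theorem from a quantitative statement, which appears to be new even for line bundles when $q\ge2$.

**0.2. Theorem.** *In the situation of 0.1, let $q=n-p$ be the codimension of $Y$. Then, as $\tau\to0$,*
$$
v_Y(\alpha,\tau)=O(\tau)\quad\text{if }q\le1,\qquad\quad
v_Y(\alpha,\tau)=O\big(|\log\tau|^{-1/(q-1)}\big)\quad\text{if }q\ge2 .
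$$

A first consequence describes the chain of cones which runs from the Kähler cone ($k=1$) to the big cone ($k=n$).

**0.3. Corollary.** *Let $X$ be in the class $\mathcal C$ and $1\le k\le n$. A class $\alpha$ contains a Kähler current which is smooth outside an analytic set of dimension $<k$ if and only if $\langle\alpha^p\rangle_Y>0$ for all irreducible $Y$ of dimension $p\ge k$.*

A second one extends the continuity theorem of [ELMNP09] to transcendental classes.

**0.4. Corollary.** *Let $X$ be in the class $\mathcal C$ and $x\in X$. The moving Seshadri constant at $x$ is a continuous function on the space of all real $(1,1)$-classes. It is positive exactly on $\mathcal K_x$.*

Here is the idea of the proof when $\omega$ is Kähler. Every positive current in $\alpha-\varepsilon\omega$ has Lelong number at least a fixed multiple of $\varepsilon$ along $Y$. Linear growth of this kind is also used in [ELMNP09]. On the other hand, Tosatti's transcendental Morse inequality [Tos26] makes the positive and negative parts of $\alpha-\varepsilon\omega$ asymptotically orthogonal, as in [BDPP13]. We show that if $\langle\alpha^p\rangle_Y$ were positive, the divisors lying over $Y$ would violate orthogonality by an amount of order $\varepsilon^q$.

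The difficulty is that the rest of the base locus produces error terms much larger than $\varepsilon^q$. We therefore keep only the divisors along which the ideal of $Y$ vanishes much more than the rest of the base locus. Section 2 proves a comparison principle and a Chern–Levine–Nirenberg inequality for such sets of divisors. They are modelled on pluripotential theory [BT82] and its non-Archimedean counterpart [BFJ15]. The error that remains is summable over dyadic scales, so it is small at some scale.

Two questions are left open. We do not know whether $O(\tau)$ holds in 0.2 when $q\ge2$. Also, the assumption $X\in\mathcal C$ is automatic when $\alpha$ is big, but we do not remove it otherwise. In particular, Conjecture 0.7 of [DP04] is not settled here.

## 1. Kähler currents, non-Kähler loci and volumes

Manifolds are compact and connected, classes are real Bott–Chern $(1,1)$-classes, and $dd^c=\frac i\pi\partial\bar\partial$. A class is *big* if it contains a Kähler current. We use the same letter for a smooth closed form or an $\mathbb R$-divisor, for its class, and for its pull-backs by modifications. A manifold which carries a big class has a Kähler modification ([DP04], 3.4).

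**1.1. Definition.** *A closed $(1,1)$-current $T$ with quasi-plurisubharmonic potentials has analytic singularities if these potentials are locally of the form $c\log\sum|g_j|+O(1)$, where the $g_j$ generate a global coherent ideal $\mathfrak a$. We call $c>0$ the exponent, and denote by $\operatorname{Sing}T$ the zero set of $\mathfrak a$.*

Outside $\operatorname{Sing}T$, products are taken in the sense of [BT82]. If $\beta,\beta'$ are smooth forms and $0\le T+\beta\le T+\beta'$, then $0\le(T+\beta)^p\le(T+\beta')^p$. Requiring smooth remainders in 1.1, or keeping only absolutely continuous parts, can only decrease $v_Y$. Our vanishing statements therefore cover these variants.

A modification $\pi$ *resolves* $T$ if $\mathfrak a$ pulls back to an invertible ideal $\mathcal O(-D)$. We then put $N_T=cD$ and have
$$
\pi^*T=[N_T]+T^\flat. \tag{1.2}
$$
The current $T^\flat$ has bounded potentials, and $T^\flat\ge\pi^*\beta$ over any open set where $T\ge\beta$. If $T\ge0$, the class of $T^\flat$ is nef, and its top self-intersection is the mass of $T^n$ outside $\operatorname{Sing}T$.

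**1.3. Theorem** (Demailly [Dem92]). *Let $T\ge\varepsilon\omega$ be a closed current on $(X,\omega)$.*

(i) *For each $\varepsilon'<\varepsilon$, the class of $T$ contains a current $T'\ge\varepsilon'\omega$ which is less singular than $T$, has analytic singularities with rational exponent, and is smooth outside $\operatorname{Sing}T'$.*

(ii) *For each $c>0$, the class of $T$ contains a current $\ge(\varepsilon-b_0c)\omega$ which is smooth outside the set where $T$ has Lelong number $\ge c$. The constant $b_0\ge1$ depends only on $(X,\omega)$.*

By (i), a class is Kähler at $x$ as soon as it contains a Kähler current with Lelong number zero at $x$. Moreover, a big class $\alpha$ contains a Kähler current $R$ with analytic singularities and rational exponent, smooth outside $\operatorname{Sing}R=E_{nK}(\alpha)$ ([Bou04], Theorem 3.17).

**1.4. Lemma.**

(i) *There is $\gamma\in(0,1]$, depending only on $(X,\omega)$, such that every closed current $T\ge\varepsilon\omega$, $\varepsilon>0$, has Lelong number $\ge\gamma\varepsilon$ at each point of the non-Kähler locus of its class.*

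(ii) *If $\alpha$ contains a Kähler current which is smooth on a punctured neighborhood of $x$, then $\alpha\in\mathcal K_x$. In particular, $E_{nK}(\alpha)$ has no isolated points.*

(iii) *If $\pi$ is a blow-up with smooth center, then $E_{nK}(\alpha)$ and $E_{nK}(\pi^*\alpha)$ agree over the complement of the center.*

*Proof.* For (i), apply 1.3 (ii) with $c=\gamma\varepsilon$ and $\gamma=1/(2b_0)$. For (ii), replace a local potential $u$ on a small ball by $\max(u,|z|^2-C)$ with $C$ large.

For (iii), the direct image of a Kähler current is a Kähler current. Conversely, let $T$ be a Kähler current on $X$ and let $F$ be the exceptional divisor. By [DP04], 3.5, there is a smooth form $\beta$ in the class of $F$ such that $\pi^*T-\eta\beta$ is a Kähler current for some $\eta>0$. Then $\pi^*T-\eta\beta+\eta[F]$ is a Kähler current in $\pi^*\alpha$. ∎

On a Kähler manifold, the volume $\operatorname{vol}(\beta)$ of a big class is the supremum of $(\beta-N_S)^n$ over the positive currents $S\in\beta$ with analytic singularities. Other classes have volume zero. The volume is invariant under modifications and does not decrease when an effective divisor is added [Bou02].

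**1.5. Theorem** (Tosatti [Tos26]; Witt Nyström [WN19] in the projective case). *For nef classes $A,B$ on a compact Kähler $n$-fold, $\operatorname{vol}(A-B)\ge A^n-nA^{n-1}\cdot B$.*

We need the following form of the orthogonality estimate. The argument is that of [BDPP13].

**1.6. Lemma.** *Let $\beta$ be a big class on a Kähler $n$-fold, and let $S_0\in\beta$ be a positive current with analytic singularities and rational exponent. For each $\zeta>0$ there is a positive current $S\in\beta$ with analytic singularities, less singular than $S_0$, such that*
$$
(\beta-N_S)^{n-1}\cdot N_S\le\zeta .
$$

*Proof.* Choose a Kähler current $S_1\in\beta$ with analytic singularities and rational exponent, such that $(\beta-N_{S_1})^n$ is close to $\operatorname{vol}(\beta)$. Define $S$ by the maximum of the potentials of $S_0$ and $S_1$. It has analytic singularities because both exponents are rational. On a common Kähler resolution, the nef class $P=\beta-N_S$ exceeds the nef class $\beta-N_{S_1}$ by an effective divisor. Hence $\operatorname{vol}(\beta)-P^n$ is as small as we wish.

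Fix a Kähler class $\omega'$ on the original manifold with $\omega'\pm\beta$ nef. Since $\omega'-P$ is pseudo-effective, all intersection numbers of $P$ and $\omega'$ lie between $0$ and $\omega'^n$. For $0\le t\le1$, apply 1.5 to
$$
P+tN_S=\big(P+t(\beta+\omega')\big)-t(P+\omega').
$$
This gives $\operatorname{vol}(\beta)\ge P^n+nt\,P^{n-1}\cdot N_S-Ct^2$, with $C$ independent of $S$. Take $t=(\operatorname{vol}(\beta)-P^n)^{1/2}$. ∎

## 2. Intersection estimates near a subvariety

In this section we work on a Kähler manifold of dimension $n\ge2$. We are given a class $h$ and two effective $\mathbb R$-divisors, $N$ and
$$
E=\sum_ie_iD_i,\qquad e_i>0,
$$
where the $D_i$ are distinct smooth prime divisors. In the application, $E$ is the inverse image of $Y$, and $N$ accounts for the rest of the base locus.

Call a class *$E$-nef* if its restriction to each $D_i$ is nef, and write $B\preceq B'$ if $B'-B$ is $E$-nef. Throughout, $\Xi$ denotes a product of $n-1$ $E$-nef classes, and $\Theta$ a product of $n-2$ such classes. Thus
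$$
D_i\cdot\Xi\ge0,\qquad D\cdot D_i\cdot\Theta\ge0\quad\text{for every prime divisor }D\ne D_i. \tag{2.1}
$$
We assume that $h$, $h-E$ and $2h-N$ are $E$-nef, and we set
$$
H=h-E,\qquad A=3h-N\succeq h .
$$

**2.2. Lemma.** *Let $P,Q$ be $E$-nef classes such that $Q-P$ is the class of an $\mathbb R$-divisor $F$. Assume that the positive part $M=F_+$, taken coefficientwise, satisfies $M\le\lambda E$. Then*
$$
M\cdot Q^{n-1}\le M\cdot P^{n-1}+\lambda\sum_{j=0}^{n-2}M\cdot h\,P^jQ^{n-2-j}.
$$

*Proof.* We have $Q^{n-1}-P^{n-1}=F\sum_j P^jQ^{n-2-j}$, so it suffices to show that $M\cdot F\cdot\Theta\le\lambda\, M\cdot h\,\Theta$. The effective divisors $M$ and $M-F$ have no common component. By (2.1), $M\cdot F\cdot\Theta\le M^2\cdot\Theta$.

Write $M=\sum x_ie_iD_i$ with $0\le x_i\le\lambda$, and put $c_{ij}=e_ie_jD_i\cdot D_j\cdot\Theta$. This matrix is symmetric, and nonnegative off the diagonal. Using $2x_ix_j\le x_i^2+x_j^2$ and then $E\preceq h$, we get
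$$
M^2\cdot\Theta=\sum_{i,j}x_ix_jc_{ij}\le\sum_{i,j}x_i^2c_{ij}
=\sum_ix_i^2e_iD_i\cdot E\cdot\Theta\le\lambda\, M\cdot h\,\Theta. \qquad∎
$$

Let $\sigma_ie_i$ be the coefficient of $D_i$ in $N$. For $\kappa>0$, the components with $\sigma_i\le\kappa$ play the role of a tubular neighborhood. The mass of $\Xi$ on this tube is
$$
m_\kappa(\Xi)=\sum_{\sigma_i\le\kappa}e_i\,D_i\cdot\Xi .
$$
It is nondecreasing in $\kappa$, and in each factor of $\Xi$ for the order $\preceq$.

**2.3. Lemma.** *Let $B,B'$ be $E$-nef classes with $B=B'-G$, where $G$ is an effective $\mathbb R$-divisor. Let $G_i$ be the coefficient of $D_i$ in $G$. Then*
$$
m_\kappa(B\Theta)\le2\,m_{2\kappa}(B'\Theta)+2\sum_{\sigma_i\le2\kappa}G_i\,D_i\cdot(H+\kappa^{-1}h)\,\Theta .
$$

*Proof.* We use the divisor $L=(2\kappa E-N)_+$ as a cut-off. Its components are the $D_i$ with $\sigma_i<2\kappa$. Its coefficients are at most $2\kappa e_i$, and at least $\kappa e_i$ when $\sigma_i\le\kappa$. Therefore
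$$
\kappa\,m_\kappa(B\Theta)\le L\cdot B\,\Theta\le2\kappa\,m_{2\kappa}(B'\Theta)-G\cdot L\cdot\Theta .
$$
If a prime divisor $D$ is not a component of $L$, then $D\cdot L\cdot\Theta\ge0$ by (2.1). If $D_i$ is a component of $L$, it does not occur in the effective divisor $L-(2\kappa E-N)$. Since
$$
2\kappa E-N=2\kappa h+(2h-N)-(2\kappa H+2h),
$$
we obtain
$$
D_i\cdot L\cdot\Theta\ge D_i\cdot(2\kappa E-N)\cdot\Theta\ge-D_i\cdot(2\kappa H+2h)\,\Theta .
$$
Sum over the components of $G$ and divide by $\kappa$. ∎

We can now estimate the mass of a tube. The important feature is the summability of the function $\chi$ below.

**2.4. Proposition.** *Write $n=p+q$ with $p,q\geq1$, and let $a\geq1$. Assume that $h^{p+1}$ vanishes on each $D_i$, and that $E\cdot H^lh^{n-1-l}\le C_0$ for $0\le l\le n-1$. There are a constant $C=C(n,a,C_0)$ and a function $\chi\ge0$ on $(0,1]$, depending only on $E,N,h,q$, with the following properties.*

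(i) *We have $\sum_{k\ge0}\chi(2^{-k})\le C$, and $\chi=0$ if $q=1$.*

(ii) *Let $0<s\le\kappa\le1$. Let $B=B'-G$, where $B,B'$ are $E$-nef, $B'\preceq A$, and $G$ is an $\mathbb R$-divisor with $0\le G\le as(E+N)$. Then*
$$
m_\kappa\big((B+A+sH)^{n-1}\big)\le C\big(s^{q-1}+\chi(\kappa)\,\kappa^{q-1}\big).
$$

*Proof.* We first eliminate $B$. Let $\kappa\le\kappa'\le2^n\kappa$. When $\sigma_i\le2\kappa'$ we have $G_i\le as(1+\sigma_i)e_i\le Cse_i$. Also $(s/\kappa')h\preceq A$. Lemma 2.3 thus gives
$$
m_{\kappa'}(B\Theta)\le C\,m_{2\kappa'}\big((A+sH)\Theta\big).
$$
For $0\le l\le n-1$ and $t>0$, put
$$
f_l(t)=m_t(H^lA^{n-1-l}),\qquad
g_l(t)=\sum_{\sigma_i\le t}\sigma_ie_i\,D_i\cdot H^lA^{n-1-l}\le t\,f_l(t).
$$
Expanding the power and removing the factors $B$ one at a time, we find
$$
m_\kappa\big((B+A+sH)^{n-1}\big)\le C\sum_{l=0}^{n-1}s^lf_l(2^n\kappa). \tag{2.5}
$$

Next we apply Lemma 2.3 to $A=3h-N$. For all $t>0$ it yields
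$$
m_t(A\Theta)\le10\,m_{2t}(h\Theta)+2\sum_{\sigma_i\le2t}\sigma_ie_i\,D_i\cdot H\Theta .
$$
We use this to replace the factors $A$ in $f_l$ by $h$, one after the other. In the error terms we use $h\preceq A$. The result is
$$
f_l(t)\le C\big(E\cdot H^lh^{n-1-l}+g_{l+1}(2^nt)\big),\qquad l\le n-2 . \tag{2.6}
$$
Put $K=2^{n^2}$. Since $f_{n-1}\le C_0$, descending induction on $l$ bounds each $f_l(t)$ by a polynomial in $t$ depending only on $n$ and $C_0$. In particular $f_l(K)\le C$ for all $l$. The terms of (2.5) with $l\ge q-1$ are therefore at most $Cs^{q-1}$. This settles the case $q=1$.

Let $q\ge2$, and define $\chi(\kappa)=g_{q-1}(K\kappa)/\kappa$. For $l\le q-2$ we have $n-1-l\geq p+1$, so the first term on the right of (2.6) vanishes. Iterating (2.6), we get
$$
s^lf_l(2^n\kappa)\le C\kappa^l\,\kappa^{q-2-l}\,g_{q-1}(K\kappa)=C\chi(\kappa)\,\kappa^{q-1}.
$$
This proves (ii). Finally, with $\mu_i=e_iD_i\cdot H^{q-1}A^p\ge0$,
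$$
\sum_{k\ge0}\chi(2^{-k})=\sum_i\mu_i\sum_{k\ge0,\ 2^k\sigma_i\le K}2^k\sigma_i\le2K\,f_{q-1}(K)\le C. \qquad∎
$$

## 3. Vanishing of the restricted volume on a smooth component

**3.1. Proposition.** *Let $\alpha$ be a big class on a hermitian manifold $(X,\omega)$, and let $Y$ be a smooth irreducible component of $E_{nK}(\alpha)$. Assume that some smooth closed real $(1,1)$-form $h$ on $X$ is positive definite near $Y$. Then the estimates of Theorem 0.2 hold for $Y$.*

*Proof.* Here $p,q\ge1$. We proceed in five steps.

*Step 1. Fixed data.* Let $R=\alpha+dd^c\psi$ be a Kähler current with analytic singularities, rational exponent and $\operatorname{Sing}R=E_{nK}(\alpha)$. Rescaling $\omega$ only rescales $\tau$, so we may assume $R\ge2\omega$. Let $\gamma$ be the constant of 1.4 (i), and let $W$ be the union of the components of $E_{nK}(\alpha)$ other than $Y$.

Choose quasi-plurisubharmonic functions $\psi_Y,\psi_W$ with analytic singularities of exponent $1$ along the ideals $\mathcal I_Y,\mathcal I_W$ ([DP04], 2.1 and 2.4). After multiplying $h$ by a large constant, we have on a neighborhood $U$ of $Y$
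$$
h\ge\omega,\qquad h\ge\alpha+\omega,\qquad h+dd^c\psi_Y\ge0,\qquad h+dd^c\psi_W\ge0 . \tag{3.2}
$$
Fix $b\ge1$ such that $h\le b\omega$ on $X$.

Consider any modification which resolves $R$ and makes $\mathcal I_Y$ and $\mathcal I_W$ invertible. Denote by $E$ and $N_W$ the divisors defined by these two ideals. By the Nullstellensatz, the ideal of $R$ contains a power of $\mathcal I_Y\mathcal I_W$. Hence there is an integer $a\ge1$, independent of the modification, such that
$$
N_R\le a(E+N_W). \tag{3.3}
$$
In what follows, constants $C$ depend only on the data fixed in this step.

*Step 2. Auxiliary currents.* Let $\delta\in(0,1]$ be rational, let $\ell\ge1$ be an integer, and assume
$$
0<\tau\le\delta\,2^{-\ell}/a. \tag{3.4}
$$
Let $T=\alpha+dd^c\varphi\ge-\tau\omega$ have analytic singularities, with $Y\not\subset\operatorname{Sing}T$. We have to estimate
$$
v=\int_{Y\setminus\operatorname{Sing}T}(T+\tau\omega)^p .
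$$
Take a Kähler modification $\pi:X'\to X$ as in Step 1 which also resolves $T$. On $X'$, write $N_R=N_R'+N_R''$, where $N'_R$ collects the components contained in $\pi^{-1}(Y)$. By (3.3), $N_R''\le aN_W$.

For each scale $\kappa\in\{1,2^{-1},\dots,2^{1-\ell}\}$, put
$$
s=\frac{\delta\kappa}{2a},\qquad\varepsilon=\frac s{2b},\qquad\nu=\frac{\gamma\varepsilon}2,\qquad u_s=(1-s)\varphi+s\psi .
$$
Then $\tau,\varepsilon,\nu\le s\le\kappa/2$ and $as\le\delta/2$. We have
$$
\alpha+dd^cu_s\ge s\omega,\qquad \alpha-\varepsilon h+dd^cu_s\ge\tfrac s2\,\omega .
$$
On $X'$, the current
$$
S_0=\pi^*(\alpha-\varepsilon h+dd^cu_s)-(1-s)[N_T]-s[N_R'']
$$
is the sum of $s[N_R']$ and a current $\ge\frac s2\pi^*\omega$ with bounded potentials. The class of the latter is nef with positive self-intersection, hence big by [DP04], 2.12. So the class $\beta$ of $S_0$ is big. Moreover, $S_0$ has analytic singularities with rational exponent.

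Apply Lemma 1.6 with $\zeta=s^{q+1}$. This gives a current $S\in\beta$ for each of the $\ell$ scales. Choose a single Kähler modification $X''\to X'$ which resolves all these currents, and on which $E$ has smooth components. From now on all divisors are pulled back to $X''$. Set
$$
G=sN_R''+N_S,\qquad P=\beta-N_S=\alpha-\varepsilon h-(1-s)N_T-G .
$$
The class $P$ is nef. Since $N_S\le sN_R'$, we have
$$
0\le G\le as(E+N_W),\qquad G\le N_S+asN_W,\qquad P^{n-1}\cdot N_S\le s^{q+1}. \tag{3.5}
$$

*Step 3. A lower bound for $G$.* The map $X''\to X$ factors through the blow-up of $Y$. Let $E_0$ be the strict transform of the exceptional divisor of this blow-up, or of $Y$ itself if $q=1$. It has coefficient $1$ in $E$, and it occurs neither in $N_T$ nor in $N_W$. We claim that
$$
G\ge2\nu E_0 . \tag{3.6}
$$

The positive current $S+(1-s)[N_T]+s[N_R'']$ lies in the class $\pi^*(\alpha-\varepsilon h)$. It is therefore the pull-back of a positive current $\alpha-\varepsilon h+dd^cf$ on $X$. The coefficient of $E_0$ in $G$ is the generic Lelong number of $f$ along $Y$.

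Now $dd^c\pi^*(f-u_s)=S-S_0$, and $S_0$ has locally bounded potentials outside $\pi^{-1}(Y)$. Thus, for a neighborhood $U'\Subset U$ of $Y$, there is a number $c$ such that $f-c\le u_s$ outside $U'$. Put $u=\max(f-c,u_s)$.

On $U$ we have both $\alpha+dd^cf\ge\varepsilon h\ge\varepsilon\omega$ and $\alpha+dd^cu_s\ge\varepsilon\omega$. Outside $U'$ we have $u=u_s$. Hence $\alpha+dd^cu\ge\varepsilon\omega$ on all of $X$. By 1.4 (i), $u$ has Lelong number $\ge\gamma\varepsilon=2\nu$ along $Y$. The same holds for $f$, because $f\le u+c$. This proves (3.6).

*Step 4. Comparison.* Put $N=N_T+N_W$. By (1.2) and (3.2), each of the classes
$$
h,\qquad h-\alpha,\qquad H=h-E,\qquad h-N_T,\qquad h-N_W,\qquad\theta=\alpha+\tau h-N_T
$$
has a representative with bounded potentials which is positive over $U$. These classes are therefore $E$-nef. We are in the setting of Section 2, with $A=3h-N$.

Each component of $E$ maps to $Y$, so $h^{p+1}$ vanishes on it. The numbers $E\cdot H^lh^{n-1-l}$ can be computed on the blow-up of $Y$, so they depend only on the fixed data. Proposition 2.4 thus applies with uniform constants, and its function $\chi$ is the same for all $\ell$ scales.

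Consider the $E$-nef classes
$$
Q=\theta+\delta A+\nu H,\qquad\widetilde P=P+\eta h,\qquad\text{where }\ \eta=\varepsilon+\tau+3\delta+\nu\le6\delta .
$$
The difference $Q-\widetilde P$ is the class of the divisor
$$
F=G-sN_T-\delta N-\nu E .
$$
By (3.5) and the inequality $as\le\delta/2$, we have $F\le N_S$ and $F\le\frac\delta2(\kappa E-N)$. Combining this with (3.6), we see that $M=F_+$ satisfies
$$
\nu E_0\le M\le asE,\qquad M\le N_S, \tag{3.7}
$$
and that $M$ involves only components with $\sigma_i\le\kappa$.

We first bound $M\cdot Q^{n-1}$ from below. By (3.7) and (2.1),
$$
M\cdot Q^{n-1}\ge\nu^q\,E_0\cdot\theta^pH^{q-1}.
$$
On $E_0$, the class $\theta$ is represented by a positive current with bounded potentials, whose products put no mass on proper analytic subsets. Outside the inverse image of $\operatorname{Sing}T$, this current is the pull-back of $(T+\tau h)|_Y$. Moreover, $E_0$ is a modification of the projectivized normal bundle of $Y$, and $H^{q-1}$ has degree $1$ on the fibres of that bundle. Integrating along the fibres, we get
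$$
M\cdot Q^{n-1}\ge\nu^q\int_{Y\setminus\operatorname{Sing}T}(T+\tau h)^p\ge\nu^qv . \tag{3.8}
$$

For the upper bound, we have $M\cdot P^{n-1}\le N_S\cdot P^{n-1}\le s^{q+1}$ by (3.5) and (3.7). Also
$$
\widetilde P^{n-1}-P^{n-1}=\eta h\sum_j\widetilde P^jP^{n-2-j}.
$$
Lemma 2.2, applied to $\widetilde P$ and $Q$ with $\lambda=as\le\delta$, therefore gives
$$
M\cdot Q^{n-1}\le s^{q+1}+C\delta\,M\cdot h\,(P+Q+h)^{n-2}
\le s^{q+1}+C\delta s\;m_\kappa\big((P+Q+h)^{n-1}\big).
$$
To estimate the last mass, put
$$
B'=h-(1-s)N_T,\qquad B=B'-G=P+(h-\alpha)+\varepsilon h .
$$
Both classes are $E$-nef, and $B'\preceq A$. We have $P\preceq B$. Since $\theta\preceq A$, we also have $Q\preceq2A+sH$. By (3.5), Proposition 2.4 (ii) applies and yields
$$
M\cdot Q^{n-1}\le s^{q+1}+C\delta s\big(s^{q-1}+\chi(\kappa)\kappa^{q-1}\big).
$$
Compare this with (3.8), recalling that $\nu=\gamma s/(4b)$, $\kappa=2as/\delta$ and $s\le\delta$. At each of the $\ell$ scales we obtain
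$$
v\le C\big(\delta+\delta^{2-q}\chi(\kappa)\big). \tag{3.9}
$$

*Step 5. Choice of the parameters.* Let $\tau$ be small. If $q=1$, then $\chi=0$. Take $\ell=1$ and a rational $\delta\in[2a\tau,3a\tau]$. Then (3.4) holds, and (3.9) gives $v\le C\tau$.

If $q\ge2$, let $\ell$ be the largest integer with $a\tau\le4^{-\ell}$. Take a rational $\delta\le1$ such that
$$
\ell^{-1/(q-1)}\le\delta\le2\,\ell^{-1/(q-1)}.
$$
Then $\delta\ge2^{-\ell}$, so (3.4) holds. By 2.4 (i), one of the $\ell$ scales satisfies $\chi(\kappa)\le C/\ell$. At that scale, (3.9) gives
$$
v\le C\ell^{-1/(q-1)}\le C|\log\tau|^{-1/(q-1)}.
$$
In both cases $C$ is independent of $T$ and $\tau$, and the proposition follows. ∎

## 4. Numerical characterization of the local Kähler cones

We use the fact that a submanifold of a manifold in the class $\mathcal C$ is again in $\mathcal C$, and thus has a Kähler modification ([Fuj78], [Var89]).

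*Proof of Theorem 0.2.* We have $p\ge1$ by 1.4 (ii). We are free to blow up smooth centers which do not contain $Y$. Indeed, the strict transform of $Y$ is still a component of the non-Kähler locus by 1.4 (iii). The number $v_Y(\alpha,\tau)$ does not decrease, provided the new hermitian form dominates the pull-back of $\omega$. By embedded resolution of singularities, we may therefore assume that $Y$ is smooth. There are two cases.

*Case 1: $\alpha|_Y$ is not big.* This includes the case $Y=X$. Take a Kähler modification of $Y$, and on it a Kähler form $\omega'$ which dominates the pull-backs of $\omega$ and $\alpha$. Let $\tau\le1$, and let $T$ be a current as in the definition of $v_Y(\alpha,\tau)$.

On a resolution of $T|_Y$, the class $P=\alpha+\tau\omega'-N_T$ is nef, and $P^p$ is at least the mass of $(T+\tau\omega)^p$ on $Y\setminus\operatorname{Sing}T$. The class $P-\tau\omega'=\alpha-N_T$ is not big, while $2\omega'-P$ is pseudo-effective. By 1.5,
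$$
P^p\le p\tau\,P^{p-1}\cdot\omega'\le p\,2^{p-1}\tau\,\omega'^p .
$$
Hence $v_Y(\alpha,\tau)=O(\tau)$.

*Case 2: $\alpha|_Y$ is big.* Then $Y\ne X$. Since $Y$ is a component of $E_{nK}(\alpha)$, the class $\alpha$ is big. It remains to find the form $h$ required in Proposition 3.1. If $X$ is Kähler, any Kähler form will do.

In general, the proof of [DP04], 3.4, provides a sequence $Y'\to Y$ of blow-ups with smooth centers and an $\mathbb R$-divisor $D$ on $Y'$, with simple normal crossing support, such that $\alpha-D$ is a Kähler class on $Y'$. Perform the same blow-ups in $X$, so that the strict transform of $Y$ becomes $Y'$.

Then blow up the components of $D$, one after another, in the ambient manifold. This leaves $Y'$ unchanged, and each new exceptional divisor cuts out on $Y'$ the corresponding component of $D$. Thus $D$ becomes the restriction of an $\mathbb R$-divisor $\widetilde D$ on the ambient manifold. The class $\alpha-\widetilde D$ is Kähler on $Y'$. By [DP04], 3.3 (i), it has a smooth representative $h$ which is positive definite near $Y'$. Proposition 3.1 now applies. ∎

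*Proof of the Main Theorem and of Corollary 0.3.* By Theorem 0.2, we have $\langle\alpha^p\rangle_Y=0$ for every component $Y$ of $E_{nK}(\alpha)$. On the other hand, suppose that $Y\not\subset E_{nK}(\alpha)$. A Kähler current $R\in\alpha$ with $\operatorname{Sing}R=E_{nK}(\alpha)$ then gives
$$
\langle\alpha^p\rangle_Y\ge\int_{Y_{\rm reg}\setminus\operatorname{Sing}R}R^p>0 .
$$
Both statements follow from these two facts. ∎

**4.1. Remark.** Let us check that 0.1 contains the theorem of Demailly and Păun. Let $X$ be Kähler and $\alpha$ nef. Using smooth forms $T\ge-\tau\omega$, we see that $\langle\alpha^p\rangle_Y\ge\int_Y\alpha^p$. A class in $\overline{\mathcal K}\cap\mathcal P$ therefore has empty non-Kähler locus, and is Kähler. So the convex cone $\mathcal K$ is both open and closed in $\mathcal P$.

**4.2. Remark.** By the Main Theorem, the conditions $\langle\alpha^p\rangle_Y>0$ define an open cone. Remark 4.2 of [DP04] raises the question whether $\mathcal P$ is always open. It is not.

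Let $Z$ be a very general complex $2$-torus. It is simple, it is not projective, and $\operatorname{End}Z=\mathbb Z$. No nonzero subquotient of $X=Z\times Z$ is an abelian variety. By Ueno's structure theorem ([Uen75], §10), every irreducible subvariety of $X$ is then a translate of a subtorus. The proper nonzero subtori are the images $Z_{j,k}$ of the maps $z\mapsto(jz,kz)$, for $(j,k)\in\mathbb Z^2\setminus\{0\}$.

With linear coordinates $z$ and $w$ on the two factors, put, for $\lambda>0$,
$$
\alpha_\lambda=i\big(dz_1\wedge d\bar z_1-2\,dw_1\wedge d\bar w_1+dz_2\wedge d\bar z_2-\lambda\,dw_2\wedge d\bar w_2\big).
$$
Then $\int_X\alpha_\lambda^4>0$, and $\int_{Z_{j,k}}\alpha_\lambda^2$ is a positive multiple of $(j^2-2k^2)(j^2-\lambda k^2)$. Hence $\alpha_\lambda\in\mathcal P$ if and only if $\lambda=2$.

## 5. Continuity of moving Seshadri constants

Let $\pi$ be the blow-up of a point $x$, with exceptional divisor $E_x$. The *moving Seshadri constant* of $\alpha$ at $x$ is
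$$
\epsilon(\alpha,x)=\sup\big\{t>0\;;\ E_{nK}(\pi^*\alpha-tE_x)\cap E_x=\emptyset\big\},
$$
with $\sup\emptyset=0$.

*Proof of Corollary 0.4.* Let $t$ belong to the set above. Take a Kähler current in $\pi^*\alpha-tE_x$ which has analytic singularities and is smooth near $E_x$. Its direct image is a Kähler current in $\alpha$. On a small ball $\mathbb B$ around $x$, it has a potential $u=t\log|z|+O(1)$ which is smooth outside $x$.

By 1.4 (ii), $\alpha\in\mathcal K_x$. Conversely, if $\alpha\in\mathcal K_x$, the proof of 1.4 (iii) shows that $\epsilon(\alpha,x)>0$. Lelong numbers of positive currents in a fixed class are bounded, so $\epsilon(\alpha,x)$ is finite. By adding currents, we see that $\epsilon(\cdot,x)$ is concave on the open convex cone $\mathcal K_x$. It is therefore continuous there.

Now replace $u$ by $\max(u,-C)$ on $\mathbb B$, with $C$ large. We get a positive current in $\alpha$ with analytic singularities which is not singular at $x$. Let $Y\ni x$ be irreducible of dimension $p\ge1$. Stokes' formula and the comparison theorem for Lelong numbers ([Dem12], III.7) give
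$$
\langle\alpha^p\rangle_Y\ge\int_{\mathbb B}\big(dd^c\max(u,-C)\big)^p\wedge[Y]=\int_{\mathbb B}(dd^cu)^p\wedge[Y]\ge t^p .
$$
Thus $\epsilon(\alpha,x)^p\le\langle\alpha^p\rangle_Y$ for every class $\alpha$.

Finally, suppose $\alpha\notin\mathcal K_x$, and let $Y$ be a component of $E_{nK}(\alpha)$ through $x$. Let $\alpha'=\alpha+\beta$, where $\beta$ is a smooth closed form with $-\tau\omega\le\beta\le\tau\omega$. If $T'\in\alpha'$ satisfies $T'\ge-\tau\omega$, then $T=T'-\beta$ lies in $\alpha$, and $T+2\tau\omega\ge T'+\tau\omega\ge0$. Hence
$$
\epsilon(\alpha',x)^p\le v_Y(\alpha',\tau)\le v_Y(\alpha,2\tau).
$$
By Theorem 0.2, the right hand side tends to $0$ with $\tau$. Since $\epsilon(\alpha,x)=0$, this proves continuity at $\alpha$. ∎

## References

**[BT82]** Bedford, E., Taylor, B.A. — *A new capacity for plurisubharmonic functions*, Acta Math. **149** (1982).

**[Bou02]** Boucksom, S. — *On the volume of a line bundle*, Internat. J. Math. **13** (2002).

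**[Bou04]** Boucksom, S. — *Divisorial Zariski decompositions on compact complex manifolds*, Ann. Sci. École Norm. Sup. **37** (2004).

**[BDPP13]** Boucksom, S., Demailly, J.-P., Păun, M., Peternell, Th. — *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. **22** (2013).

**[BFJ15]** Boucksom, S., Favre, C., Jonsson, M. — *Solution to a non-Archimedean Monge–Ampère equation*, J. Amer. Math. Soc. **28** (2015).

**[CT15]** Collins, T., Tosatti, V. — *Kähler currents and null loci*, Invent. Math. **202** (2015).

**[CT16]** Collins, T., Tosatti, V. — *A singular Demailly–Păun theorem*, C. R. Math. **354** (2016).

**[CT22]** Collins, T., Tosatti, V. — *Restricted volumes on Kähler manifolds*, Ann. Fac. Sci. Toulouse Math. **31** (2022).

**[Dem92]** Demailly, J.-P. — *Regularization of closed positive currents and intersection theory*, J. Algebraic Geom. **1** (1992).

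**[Dem12]** Demailly, J.-P. — *Complex analytic and differential geometry*, online book, 2012.

**[DP04]** Demailly, J.-P., Păun, M. — *Numerical characterization of the Kähler cone of a compact Kähler manifold*, Ann. of Math. **159** (2004). Statement numbers refer to arXiv:math/0105176.

**[ELMNP09]** Ein, L., Lazarsfeld, R., Mustață, M., Nakamaye, M., Popa, M. — *Restricted volumes and base loci of linear series*, Amer. J. Math. **131** (2009).

**[Fuj78]** Fujiki, A. — *Closedness of the Douady spaces of compact Kähler spaces*, Publ. RIMS **14** (1978).

**[Nak00]** Nakamaye, M. — *Stable base loci of linear series*, Math. Ann. **318** (2000).

**[Tos26]** Tosatti, V. — *Transcendental Morse inequality on Kähler manifolds*, arXiv:2608.30153.

**[Uen75]** Ueno, K. — *Classification theory of algebraic varieties and compact complex spaces*, Lecture Notes in Math. **439**, Springer, 1975.

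**[Var89]** Varouchas, J. — *Kähler spaces and proper open morphisms*, Math. Ann. **283** (1989).

**[Vu23]** Vu, D.-V. — *Derivative of volumes of big cohomology classes*, preprint, 2023.

**[Vu26]** Vu, D.-V. — *Big and nef cohomology classes on compact Kähler spaces*, arXiv:2609.07489.

**[WN19]** Witt Nyström, D. — *Duality between the pseudoeffective and the movable cone on a projective manifold*, with an appendix by S. Boucksom, J. Amer. Math. Soc. **32** (2019).

**[WN24]** Witt Nyström, D. — *Deformations of Kähler manifolds to normal bundles and restricted volumes of big classes*, J. Differential Geom. **128** (2024).
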